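# Faltings heights of higher-dimensional varieties and the Northcott property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kähler–Einstein height of canonically polarized manifolds over $\overline{\mathbb Q}$, which is Odaka's generalization of the Faltings height, is a Weil height for the CM line bundle on the moduli space. In particular it has the Northcott property in every dimension. We also attach a birational height to each space of pluricanonical forms, and prove the Northcott property for it in bounded families of varieties with good minimal models. No semistable reduction or minimal model program in mixed characteristic is used.

## 1. Introduction

Faltings [Fa] defined an intrinsic height for abelian varieties. He showed that only finitely many principally polarized abelian varieties of given dimension have bounded height and a field of definition of bounded degree. Our subject is the same finiteness problem for varieties of general type and for Calabi–Yau manifolds. The first result is the following.

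**Theorem 1.1.** *Let $M$ be the coarse moduli space of stable varieties of dimension $n$ and volume $V$, and let $h_{\rm CM}$ be a Weil height for its CM line bundle. There is a constant $C$ such that*
$$|h_{\rm KE}(X)-h_{\rm CM}([X])|\le C$$
*for every smooth projective $n$-fold $X$ over $\overline{\mathbb Q}$ with $K_X$ ample and $K_X^n=V$. In particular, up to isomorphism only finitely many such $X$ have bounded $h_{\rm KE}$ and are defined over a number field of bounded degree.*

Here is the definition of $h_{\rm KE}$. A *model* of $X$ consists of a number field $k$, a normal flat projective $\mathcal O_k$-scheme $\mathcal X$ with $\mathcal X\otimes\overline{\mathbb Q}\simeq X$, and a relatively ample Hermitian $\mathbb Q$-line bundle $\overline{\mathcal L}$ extending $K_X$, with positive curvature forms $\omega_\sigma$. Let $\overline K_{\mathcal X}$ be the relative canonical divisor with the metrics $\|\eta\|^2=|\eta\wedge\bar\eta|/\mu_\sigma$, where $\mu_\sigma=\omega_\sigma^n/V$. Set
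$$\mathcal M(\mathcal X,\overline{\mathcal L})=\frac{(n+1)\,\overline{\mathcal L}^{\,n}\cdot\overline K_{\mathcal X}-n\,\overline{\mathcal L}^{\,n+1}}{[k:\mathbb Q]},\qquad h_{\rm KE}(X)=\inf_{\text{models}}\mathcal M(\mathcal X,\overline{\mathcal L}).$$
Up to normalization, this is the intrinsic modular height of Odaka [Od]. As a function of the metric, $\mathcal M$ is the Mabuchi functional, which the Kähler–Einstein metric minimizes.

Odaka related this height to the CM line bundle, to minimal models, and to the heights of Bost [Bo] and Zhang [Zh], which depend on a projective embedding. Andreasson and Berman [AB] developed it further. For curves one can study it on the moduli space of stable curves over $\mathbb Z$. In higher dimension, stable models over rings of integers are not known to exist in general, and to our knowledge the Northcott property was open. The archimedean counterpart of Theorem 1.1 is known: Song, Sturm and Wang [SSW] proved that the Weil–Petersson potential is continuous on the compactified moduli space.

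Our second result is birational. At each place, $H^0(X,mK_X)$ has a canonical size function. At infinity it is the $L^{2/m}$ pseudo-norm of Narasimhan and Simha [NS], and at finite places it is the supremum of Temkin's Kähler seminorm [Te]. Let $h_m(X)$ be the arithmetic degree of the determinant (Definition 2.2.1).

**Theorem 1.2.** *Let $X\to S$ be a smooth projective morphism of varieties over a number field $k$, whose geometric fibers are connected and have good minimal models. Let $m\ge2$ be such that the fibers have $P_m>0$. Then for all $d$ and $C_0$, the fibers $X_s$ with $[k(s):k]\le d$ and $h_m(X_s)\le C_0$ lie in finitely many birational classes over $\overline{\mathbb Q}$.*

**Corollary 1.3.** *Each of the following sets of $n$-folds, defined over number fields of degree at most $d$, contains finitely many birational classes.*

1. *Varieties of general type with volume at most $V$, $P_m>0$ and $h_m\le C_0$, for a fixed $m\ge2$.*
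2. *Polarized manifolds with trivial canonical bundle, given Hilbert polynomial and $h_1\le C_0$.*

The difficulty lies at the finitely many primes where a given family has bad reduction. We handle them with forms $d\log f_1\wedge\dots\wedge d\log f_n$. Such forms generate the relative canonical bundle of a toroidal family in characteristic zero, and they have no vertical pole on any normal arithmetic model. So one degeneration over $\overline{\mathbb Q}$ controls all models of all its smooth fibers at once. Positivity of direct images then turns these local estimates into finiteness.

The local estimates are in §2. We prove Theorem 1.2 and its corollary in §3, and Theorem 1.1 in §4. The constants are not made effective, and Fano varieties are not treated.

## 2. Canonical norms on pluricanonical forms

### 2.1. Metrics on algebraic bundles

A place $v$ of $\overline{\mathbb Q}$ is normalized to extend some $|\cdot|_p$, $p\le\infty$. The letter $c$ denotes a system of constants $c_p\ge1$ with $c_p=1$ for almost all $p$; at a place over $p$ it means $c_p$. The letter $C$ denotes a real constant. Both may change from line to line, but neither depends on the point of the base under consideration. All fixed data are defined over a number field $k$, which we enlarge when necessary.

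A *chart* is an affine variety $W$ with chosen generators of its coordinate ring. Let $W^\flat$ be the set of its points, with values in valued extensions $(F,w)$ of $(\overline{\mathbb Q},v)$, at which the generators have absolute value at most $1$. Every regular function is bounded by some $c$ on $W^\flat$.

Every open cover of a projective variety has a finite refinement by charts whose sets $W^\flat$ contain all such points. Indeed, embed the variety by sections $z_j$ of a high power of an ample bundle, each vanishing outside one member of the cover. Then take the charts $\{z_j\ne0\}$ with generators $z_i/z_j$.

A *standard metric* on a vector bundle $\mathcal E$ over a projective variety is a Galois invariant family of norms at all these points, continuous at infinity, such that every section of $\mathcal E$ or $\mathcal E^*$ over a chart $W$ is bounded by some $c$ on $W^\flat$. One obtains such a metric by embedding $\mathcal E$ as a subbundle of $\mathcal O(a)^{\oplus N}$. Pull-backs of standard metrics are standard, and bundle morphisms are bounded by some $c$. For a line bundle $\lambda$, a point $b$ defined over $k'\supset k$ and $0\ne e\in\lambda_b$, the sum
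$$-\frac1{[k':\mathbb Q]}\sum_{v\text{ of }k'}[k'_v:\mathbb Q_p]\log\|e\|_v\tag{2.1}$$
is a Weil height $h_\lambda(b)$. See [BG, Ch. 2] for this formalism.

### 2.2. The norms on a single variety

Let $X$ be a smooth projective $n$-fold over $\overline{\mathbb Q}$ with function field $F$. A *logarithmic form* is a nonzero form $\ell=d\log f_1\wedge\dots\wedge d\log f_n$ with $f_i\in F^*$.

**Definition 2.2.1.** For $s\in H^0(X,mK_X)$ put
$$\|s\|_v=\Big(\int_{X_v(\mathbb C)}|s\wedge\bar s|^{1/m}\Big)^{m/2}\quad(v\mid\infty),\qquad\|s\|_v=\sup_w\,\inf_\ell\,|s/\ell^m|_w\quad(v\nmid\infty).$$
Here $w$ runs over the absolute values of $F$ extending $v$, and $\ell$ over the logarithmic forms. If $P=P_m(X)>0$ and $0\ne e\in\det H^0(X,mK_X)$, put
$$\|e\|_v=\inf\Big\{\prod_i\|s_i\|_v\ ;\ s_1\wedge\dots\wedge s_P=e\Big\}.$$
Define $h_m(X)$ by (2.1), where $k'$ is a field of definition of $X$ and $e$.

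These norms are birationally invariant and Galois equivariant. Proposition 3.1.1, applied over a point, shows that (2.1) is a finite sum of finite terms. It is independent of $e$ by the product formula.

**Lemma 2.2.2.** *Let $x_1,\dots,x_n$ be étale coordinates on an affine neighborhood $U$ of $y\in X(\overline{\mathbb Q})$. Suppose that the Taylor series in $t=x-x(y)$ of all functions in $\mathcal O(U)$ converge for $|t_i|_v<\rho$. If $s=a\,(dx_1\wedge\dots\wedge dx_n)^m$, then $\|s\|_v\ge\rho^{nm}|a(y)|_v$.*

*Proof.* At infinity the series embed the polydisc in $X_v(\mathbb C)$, and the mean value inequality for $|a|^{2/m}$ applies.

At a finite place, take $\rho'<\rho$. The Gauss norm $\max_\alpha|a_\alpha|_v\rho'^{|\alpha|}$ of the Taylor series defines an absolute value $w$ on $F$. It satisfies $|t_i\partial_if|_w\le|f|_w$ for all $f\in F$. Hence $|\ell/\ell_0|_w\le1$ for every logarithmic form $\ell$, where $\ell_0=\bigwedge_i d\log t_i$. Therefore
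$$\inf_\ell|s/\ell^m|_w=|s/\ell_0^m|_w=\rho'^{\,nm}|a|_w\ge\rho'^{\,nm}|a(y)|_v.$$
Let $\rho'\to\rho$. ∎

The next lemma allows multiplicities divisible by the residue characteristic.

**Lemma 2.2.3.** *Let $\mathcal X$ be a normal flat projective $\mathcal O_k$-scheme with $\mathcal X\otimes\overline{\mathbb Q}=X$, and let $E$ be a component of a closed fiber. A logarithmic form with $f_i\in k(\mathcal X)$ has no pole along $E$ as a section of $K_{\mathcal X}$.*

*Proof.* Let $R$ be the local ring at the generic point of $E$, with uniformizer $y$. Let $\varpi$ be a uniformizer of the prime below, so that $\varpi R=y^bR$ with $b\ge1$. Choose $x_1,\dots,x_n\in R$ whose residues form a separating transcendence basis over the finite residue field.

The map $(x,y):\operatorname{Spec}R\to\mathbb A^{n+1}_{\mathcal O_k}$ is unramified. Étale locally it therefore identifies $\operatorname{Spec}R$ with a hypersurface $\Phi=0$, where $\Phi\equiv(\text{unit})\cdot y^b \pmod\varpi$. It follows that $\partial\Phi/\partial x_i\in y^bR$. If $\tau$ is the residue generator of $K_{\mathcal X}$, then
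$$\bigwedge_j dx_j=\pm\frac{\partial\Phi}{\partial y}\,\tau,\qquad\frac{dy}y\wedge\bigwedge_{j\ne i}dx_j=\pm\frac1y\frac{\partial\Phi}{\partial x_i}\,\tau,$$
and both lie in $R\tau$. Every $d\log f$ is an $R$-linear combination of $dy/y$ and the $dx_i$, so the lemma follows. ∎

### 2.3. Estimates in families

**Set up 2.3.1.** Let $f:Y\to B$ be a morphism of projective varieties with connected fibers of dimension $n$. It is *weakly semistable* if $B$ is smooth, $f$ is flat with reduced fibers, and $f$ is toroidal for boundaries $f^{-1}(D)$ and $D$, where $D$ is a simple normal crossing divisor.

By Abramovich and Karu [AK, Theorem 0.3], every projective family with geometrically integral generic fiber becomes weakly semistable after an alteration of the base and a modification of the total space. Then $Y$ has canonical Gorenstein singularities. The property persists under base change to a smooth variety on which the preimage of $D$ is a simple normal crossing divisor [AK, §6]. The toric charts show that it also passes to fiber powers.

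Fix such an $f$. It is smooth over $B^\circ=B\setminus D$. Let $Z\to Y$ be a projective toroidal resolution which is an isomorphism over $B^\circ$. The pull-back of $\omega_{Y/B}$ to $Z$ is $\bigwedge^n\Omega^1_{Z/B}(\log)$.

Fix a standard metric on $\omega_{Y/B}$. At infinity it defines a measure $\nu_b=|\eta\wedge\bar\eta|/\|\eta\|^2$ on each smooth fiber $Y_b$. Let $\delta_v(b)$ be the norm of the canonical section of $\mathcal O(D)$ for a standard metric, scaled so that $\delta_v\le1$ at infinity.

**Proposition 2.3.2.** *Let $b\in B^\circ(\overline{\mathbb Q})$.*

1. *Let $v$ be finite, and let $w$ extend $v$ to the function field of $Y_b$. There is a logarithmic form $\ell$ on $Y_b$, built from functions defined over $k(b)$, with $\|\ell\|(w)\ge c^{-1}$.*
2. *Let $v$ be infinite, and fix a Kähler form $\vartheta$ on $Z_v(\mathbb C)$. Then for all $T\ge0$,*
$$\nu_b(Y_b)\le C\big(1-\log\delta_v(b)\big)^n,\qquad\nu_b\{\vartheta^n\ge e^{-T}\nu_b\}\le C(1+T)^n.$$

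*Proof.* (1) The sheaf $\Omega^1_{Z/B}(\log)$ is a locally free quotient of $\Omega^1_Z(\log)$. So Zariski locally its determinant is generated by one form $\bigwedge_i d\log f_i$, with the $f_i$ invertible off the boundary. Refine this cover as in §2.1. The generic point of $Y_b$, with the absolute value $w$, lies in some $W^\flat$. There the generator has norm at least $c^{-1}$.

(2) Cover $Z_v(\mathbb C)$ by finitely many relatively compact analytic charts in which the map to $B$ is monomial. The coordinates $z_i$ are bounded, and those which do not define boundary components are bounded away from zero. In such a chart, $Y_b$ is contained in a coset of a fixed $n$-dimensional algebraic subgroup $G$ of the torus. The measure $\nu_b$ is uniformly comparable to the Haar measure of $G$.

For a set $I$ of $n$ indices, $|\bigwedge_{i\in I}d\log z_i|^2$ is a constant multiple $a_I\ge0$ of Haar measure. If $a_I>0$, the projection $G\to(\mathbb C^*)^I$ is finite, and so within the chart
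$$\nu_b\{|z_i|\ge e^{-T}\text{ for all }i\in I\}\le C(1+T)^n.\tag{2.2}$$
Each boundary coordinate divides the equation of $D$. Thus $|z_i|\ge\delta_v(b)/C$ on $Y_b$, and (2.2) gives the first estimate.

For the second, note that on $Y_b$
$$\vartheta^n\le C\sum_Ia_I\prod_{i\in I}|z_i|^2\,\nu_b.$$
Wherever $\vartheta^n\ge e^{-T}\nu_b$, there is therefore some $I$ with $a_I>0$ and $|z_i|\ge e^{-T}/C$ for all $i\in I$. Apply (2.2) again. ∎

## 3. Heights of pluricanonical type

### 3.1. Comparison with a Weil height

We keep Set up 2.3.1 and put $\mathcal E_m=f_*\omega_{Y/B}^m$, of rank $P>0$. After modifying $B$ we may assume:

$(\ast)$ *$\mathcal E_m$ is locally free, and $\mathcal E_{m,b}\to H^0(Y_b,\omega_{Y_b}^m)$ is injective for every $b\in B$.*

To arrange this, embed $\omega^m_{Y/B}$ as a subbundle of $(\omega^m_{Y/B}\otimes A)^{\oplus N}$, with $A$ sufficiently ample. The direct image $\mathcal K$ of the latter is locally free and commutes with base change. The subsheaf $\mathcal E_m\subset\mathcal K$ is saturated, and the same is true after any modification of $B$. Resolving the induced rational section of the Grassmannian of $\mathcal K$ thus makes $\mathcal E_m$ a subbundle. The injection $\mathcal E_{m,b}\to\mathcal K_b$ factors through $H^0(Y_b,\omega^m_{Y_b})$, which gives $(\ast)$.

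For $b\in B^\circ$ the map in $(\ast)$ is bijective, by invariance of plurigenera [Si]. Fix a standard metric $\|\cdot\|_{\mathcal E}$ on $\mathcal E_m$.

**Proposition 3.1.1.** *For $b\in B^\circ(\overline{\mathbb Q})$ and $s\in H^0(Y_b,mK_{Y_b})$,*
$$c^{-1}\|s\|_{\mathcal E,v}\le\|s\|_v\le c\,T_v(b)^{nm/2}\,\|s\|_{\mathcal E,v},$$
*where $T_v(b)=1-\log\delta_v(b)$ at infinity and $T_v(b)=1$ at finite places.*

At infinity, the lower bound follows Fujita's argument, in the form given in [PT, Lemma 3.3.12]. For logarithmic upper bounds of this kind see [Ta2]. What we need in addition is uniformity over all places.

*Proof.* The evaluation map $f^*\mathcal E_m\to\omega_{Y/B}^m$ is bounded by some $c$. So the upper bound follows from Proposition 2.3.2.

For the lower bound, let $Q\to B$ be the bundle of lines in $\mathcal E_m$. Let $Q_1$ be the variety of pairs $([s],y)$ over a common point of $B$ such that $f$ is smooth at $y$ and $s(y)\ne0$. The map $Q_1\to Q$ is smooth. It is surjective by $(\ast)$, because the fibers of $f$ are reduced.

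Hence this map has sections over finitely many étale neighborhoods covering $Q$. Let $Q'$ be the normalization of $Q$ in a Galois extension containing their function fields. Then $Q'\to Q$ lifts to $Q_1$ Zariski locally. By §2.1, $Q'$ is covered by the sets $W^\flat$ of finitely many charts $W$, each of which carries:

- a generator $s$ of the tautological line;
- a morphism $y:W\to U$, where $U\subset Y$ is affine with relative étale coordinates $x$;
- a unit $a\in\mathcal O(W)^*$ with $s(y)=a\,(dx)^m$.

On $W^\flat$ we have $\|s\|_{\mathcal E}\le c$ and $|a|\ge c^{-1}$.

Present $U$ over the affine space with coordinates $x$ by $N$ polynomial equations in $N$ further variables, with invertible Jacobian. The coefficients of these equations expanded at $y$, and the entries of the inverse Jacobian at $y$, are regular functions on $W$. They are therefore bounded by $c$ on $W^\flat$. By the implicit function theorem, the Taylor series at $y$ converge for $|t_i|_v<1/c$, after enlarging $c$. At the places where all these data are integral, Hensel's lemma gives radius $1$. Lemma 2.2.2 now yields $\|s\|_v\ge c^{-1}\|s\|_{\mathcal E,v}$. ∎

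**Theorem 3.1.2.** *Let $\lambda=\det\mathcal E_m$, and let $h\ge0$ be a height for an ample bundle on $B$. For all $b\in B^\circ(\overline{\mathbb Q})$,*
$$h_\lambda(b)-\frac{nmP}2\log\big(2+h(b)\big)-C\le h_m(Y_b)\le h_\lambda(b)+C.$$

*Proof.* Applied to $\|\cdot\|_{\mathcal E}$, the determinant construction of Definition 2.2.1 gives a standard metric on $\lambda$. Take determinants in Proposition 3.1.1 and sum over the places. It remains to bound the weighted average of $\log T_v(b)$ over the infinite places.

As in [Fa], we use concavity of the logarithm. Since $\delta_v\le c$ at the finite places, the average of $T_v(b)$ over the infinite ones is at most $C+h_{\mathcal O(D)}(b)\le C(2+h(b))$. ∎

### 3.2. Positivity of the determinant

The following statement is due to Kawamata [Ka] and Viehweg [Vi]. We recall why every $m\ge2$ is allowed, using two results of Păun and Takayama for a projective fiber space $g:N\to B$ between manifolds.

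- If $g_*(mK_{N/B})\ne0$, the fiberwise $m$-th Bergman kernels $B_m$ define a semipositively curved singular metric $B_m^{-1}$ on $mK_{N/B}$ [PT, Theorem 1.1].
- Let $(L,h_L)$ be semipositively curved, and suppose that $g_*((K_{N/B}+L)\otimes\mathcal I(h_L))\subset g_*(K_{N/B}+L)$ is generically an equality. Then the $L^2$ metric on the latter sheaf is Griffiths semipositive [PT, Theorem 3.3.5].

**Lemma 3.2.1.** *Suppose that $\operatorname{Var}(f)=\dim B>0$ and that the geometric generic fiber has a good minimal model. If $m\ge2$ and $\mathcal E_m\ne0$, then $\det\mathcal E_m$ is big.*

*Proof.* Under these hypotheses, [Ka, Theorem 1.1] gives some $j$ with $\det\mathcal E_j$ big. Let $q=\operatorname{rank}\mathcal E_j$, and let $g:N\to B$ be a resolution of the $q$-th fiber power of $Y$.

That fiber power is flat over $B$ and has canonical singularities. Hence $g_*(iK_{N/B})=\mathcal E_i^{\otimes q}$ outside codimension two, for $i=j,m$. For the same reason, the inclusion $\det\mathcal E_j\subset\mathcal E_j^{\otimes q}$ gives a section of $jK_{N/B}-g^*\det\mathcal E_j$. So $K_{N/B}\sim_{\mathbb Q}\Delta+g^*A$, with $\Delta$ effective and $A$ ample.

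Let $h_\Delta$ be the singular metric defined by $\Delta$, and let $h_A$ have Kähler curvature $\omega_A$. On $L=(m-1)K_{N/B}$ take
$$h_L=B_m^{-(1-\varepsilon)(m-1)/m}\,(h_\Delta\cdot g^*h_A)^{\varepsilon(m-1)},$$
with $\varepsilon>0$ so small that $h_\Delta^{\varepsilon(m-1)}$ is locally integrable. Over the regular values of $g$, a local section $s$ of $g_*(mK_{N/B})$ satisfies $|s|^2\le CB_m$ locally, and $B_m$ is locally bounded. Thus $|s|^2h_L$ is locally integrable there.

Apply the second result locally on $B$, after removing a potential of $\varepsilon(m-1)\omega_A$ from $h_L$. It shows that $\det(\mathcal E_m^{\otimes q})$ has a singular metric whose curvature dominates a positive multiple of $\omega_A$. So $\det\mathcal E_m$ is big. ∎

### 3.3. Finiteness

*Proof of Theorem 1.2.* We use Noetherian induction on $S$, for all $d$ at once. We may assume that $S$ is geometrically irreducible of positive dimension, and it suffices to treat a dense open subset. By specialization, the variation of the family is the same over $\overline{\mathbb Q}$ and over $\mathbb C$.

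Suppose first that the variation equals $\dim S$. Choose a weakly semistable model $Y\to B$ satisfying $(\ast)$. There is a dense open set $U\subset B^\circ$, quasi-finite over $S$, such that $Y_b$ is birational to $X_s$ whenever $b\in U$ lies over $s$. By Lemma 3.2.1, $\lambda$ is big. After shrinking $U$ we therefore have $h_\lambda\ge\varepsilon h-C$ on $U$, for some $\varepsilon>0$. Theorem 3.1.2 gives
$$h_m(X_s)\ge\varepsilon h(b)-\tfrac{nmP}2\log(2+h(b))-C.$$
The points $b$ in question thus have bounded height and bounded degree. By Northcott's theorem there are finitely many.

Suppose now that the variation is smaller. By its definition, after shrinking there are a quasi-finite dominant map $S'\to S$ and a dominant map $S'\to T$, with $\dim T<\dim S$, such that the birational class of the fiber depends only on the image in $T$. Shrinking further, choose a subvariety $S_1\subset S'$ which is finite and surjective over $T$.

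For $s$ of bounded degree in a dense open subset of $S$, the fiber $X_s$ is then birational to a fiber over a point of $S_1$ of bounded degree. The image of $S_1$ lies in a proper closed subset of $S$, and $h_m$ is a birational invariant. The induction hypothesis applies. ∎

*Proof of Corollary 1.3.* (1) There is an integer $r_n$ such that $|r_nK|$ is birational on every smooth projective $n$-fold of general type [HM, Ta1]. The image is defined over the same field as the variety. It is nondegenerate of degree at most $r_n^nV$, so these images are parametrized by a scheme of finite type over $\mathbb Q$.

Stratifying and resolving, we obtain finitely many smooth projective families. Keep those with one fiber of general type. All their fibers are then of general type [Si], and so have good minimal models [BCHM]. Theorem 1.2 applies.

(2) These manifolds form a bounded family by Matsusaka's theorem. For a canonical form $\eta$, the definition gives $\|\eta^2\|_v=\|\eta\|_v^2$. Hence $h_2=2h_1$, and Theorem 1.2 applies with $m=2$. ∎

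## 4. The Kähler–Einstein height

### 4.1. The reference model

We use the following facts in characteristic zero.

- The space $M$ is projective over $\mathbb Q$ [Ko2], and some finite cover of it carries a stable family [Ko1, Proposition 2.7].
- For a stable family $f:X\to B$ over a smooth base, $(X,f^*D')$ is semi-log canonical for every simple normal crossing divisor $D'$ [Ko2, Ch. 4].
- The CM $\mathbb Q$-line bundle on $M$, normalized to pull back to the Deligne pairing $\lambda=\langle K_{X/B}^{\,n+1}\rangle$, is ample [PX].

By the last fact and Northcott's theorem, the finiteness assertion of Theorem 1.1 follows from the inequality. By Noetherian induction on the finite cover and by [AK], it is enough to prove
$$h_{\rm KE}(X_b)=h_\lambda(b)+O(1)\qquad(b\in U(\overline{\mathbb Q}))\tag{4.1}$$
in the following situation.

**Set up 4.1.1.** Let $f:X\to B$ be a stable family with smooth generic fiber over a smooth projective base. Let $g:Y\to X$ be a modification such that $Y\to B$ is as in 2.3.1. Let $U\subset B^\circ$ be a dense open set over which $X_b$ is smooth and $Y_b\to X_b$ is birational.

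Choose $r$ and a very ample $H$ on $B$ such that $A=rK_{X/B}+f^*H$ is very ample. It embeds $X$ in $\mathbb P^N$. The Fubini–Study metrics at infinity and the maximum norms at finite places, on $A$ and $H$, give a standard metric on $rK_{X/B}$. We write $\|\eta\|_0=\|\eta^r\|^{1/r}$.

For $b\in U(k')$, let $\mathcal X_b$ be the normalization of the closure of $X_b$ in $\mathbb P^N_{\mathcal O_{k'}}$. The metric $\|\cdot\|_0$ is that of the model
$$\overline{\mathcal L}_0=\tfrac1r\big(\overline{\mathcal O}(1)-\overline H_b\big)$$
on $\mathcal X_b$, where $\overline H_b$ is pulled back from $\operatorname{Spec}\mathcal O_{k'}$.

The Chow form $R_b$ of $X_b$ defines a morphism from $B$ to a projective space, under which $\mathcal O(1)$ pulls back to $\langle A^{n+1}\rangle=r^{n+1}\lambda+(n+1)r^nVH$ [Zh]. The height of $X_b\subset\mathbb P^N$ differs from the Weil height of $R_b$ by an amount bounded in terms of $N$ and the degree [BGS, §4.3]. Consequently
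$$\overline{\mathcal L}_0^{\,n+1}/[k':\mathbb Q]=h_\lambda(b)+O(1).\tag{4.2}$$

**Lemma 4.1.2.**

1. *The metric of 2.3.1 satisfies $\|\eta\|\le c\,\|\eta\|_0$.*
2. *On a standard affine chart $W$ of $X\subset\mathbb P^N$, a wedge $dz_I$ of differentials of $n$ affine coordinates satisfies $\|dz_I\|_0\le c$ on $W^\flat$.*

*Proof.* The variety $X$ is normal, and $f$ is smooth in codimension one on $X$. So $(dz_I)^r$ is a regular section of $rK_{X/B}$ over $W$, which gives (2).

For (1) it suffices to show that $X$ is canonical, since then $K_{Y/B}-g^*K_{X/B}$ is effective. A divisor $E$ over $X$ which dominates $B$ has discrepancy $a(E,X)\ge0$, because the generic fiber is smooth. Otherwise, near its generic point, the center of $E$ lies over a smooth divisor $D'$. Then $a(E,X)\ge a(E,X,f^*D')+1\ge0$. ∎

At an infinite place, let $\theta$ be the curvature form of $\overline{\mathcal L}_0$ on $X_b$, and put
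$$\nu_0=|\eta\wedge\bar\eta|/\|\eta\|_0^2,\qquad J=\theta^n/(V\nu_0).$$
Lemma 4.1.2 gives $\nu_0\le C\nu_b$ and $J\le C$.

We shall also use the following formula. Let $(\mathcal X,\overline{\mathcal L})$ be a model over $k'$. Let $\overline{\mathcal L}'$ be another Hermitian $\mathbb Q$-line bundle on $\mathcal X$ extending the canonical bundle, with associated measures $\nu'_\sigma$. Then $K_{\mathcal X}-\mathcal L'$ is a vertical divisor, and
$$\overline{\mathcal L}^{\,n}\cdot(\overline K_{\mathcal X}-\overline{\mathcal L}')=\sum_{\mathfrak p}\sum_{E\subset\mathcal X_{\mathfrak p}}\operatorname{ord}_E(K_{\mathcal X}-\mathcal L')\,(\mathcal L^n\cdot E)\log N\mathfrak p+\frac V2\sum_\sigma\int\log\frac{\mu_\sigma}{\nu'_\sigma}\,d\mu_\sigma.\tag{4.3}$$

### 4.2. The lower bound

The mass of $\nu_0$ can be unbounded as the fiber degenerates. We correct this by an iterated logarithm, a barrier familiar from the study of degenerating Kähler–Einstein metrics [DGG, SSW]. Write $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\theta_\varphi=\theta+dd^c\varphi$.

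**Lemma 4.2.1.** *For $b\in U(\overline{\mathbb Q})$ and each infinite place, there is a smooth function $\varphi$ on $X_b$ with*
$$\theta_\varphi\ge0,\qquad\int e^\varphi\,d\nu_0\le C,\qquad\sum_{j=0}^n\int\varphi\,\theta_\varphi^j\wedge\theta^{n-j}\ge-C.$$

*Proof.* We first show that for $T\ge0$,
$$\nu_0\{J\ge e^{-T}\}\le C(1+T)^n.\tag{4.4}$$
On $Y_b$ write $\nu_0=Cq\,\nu_b$ with $0\le q\le1$, and note that $\theta\le C\vartheta$. On the set where $J\ge e^{-T}$ and $e^{-i-1}<q\le e^{-i}$, we have $\vartheta^n\ge C^{-1}e^{-T-i}\nu_b$. By Proposition 2.3.2(2), this set has $\nu_0$-measure at most $Ce^{-i}(1+T+i)^n$. Summing over $i\ge0$ gives (4.4).

The Ricci form of a submanifold of $\mathbb P^N$ of dimension $n$ is at most $n+1$ times the Fubini–Study form. Hence $dd^c\log J\ge-\kappa\theta$, with $\kappa=(n+1)r+1$. Put $T_0=(n+1)\kappa$. Since $J\le C$, there is a uniform constant $C_1$ such that $\psi=\log J-C_1\le-T_0$. Define
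$$\varphi=-(n+1)\log(-\psi).$$
This is a convex increasing function of $\psi$ with derivative at most $1/\kappa$, so $\theta_\varphi\ge0$. Summing (4.4) over dyadic values of $T$ gives
$$\int e^\varphi d\nu_0=\int|\psi|^{-n-1}d\nu_0\le C.$$
Because $J=e^{\psi+C_1}$, this also gives $\int_{\{\psi<-T\}}\theta^n\le C/T$.

Let $-T\le-T_0$ be a regular value of $\psi$. Along $\{\psi=-T\}$, the function $\varphi$ agrees to first order with $\frac{n+1}T\psi+\text{const}$. By Stokes' theorem,
$$\int_{\{\psi<-T\}}\theta_\varphi^n=\int_{\{\psi<-T\}}\Big(\theta+\frac{n+1}T\,dd^c\psi\Big)^n.$$
The form on the right is semipositive and at most $\theta+\frac{n+1}T(\kappa\theta+dd^c\psi)$. Expanding the power, we obtain
$$\int_{\{\psi<-T\}}\theta_\varphi^n\le\int_{\{\psi<-T\}}\theta^n+V\big((1+T_0/T)^n-1\big)\le\frac CT.$$
Integration against $dT/T$ yields $\int|\varphi|\,\theta_\varphi^n\le C$. Finally, integration by parts shows that $\int\varphi\,\theta_\varphi^j\wedge\theta^{n-j}\ge\int\varphi\,\theta_\varphi^n$ for every $j$. ∎

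**Proposition 4.2.2.** *For $b\in U(\overline{\mathbb Q})$, every model of $X_b$ satisfies $\mathcal M(\mathcal X,\overline{\mathcal L})\ge h_\lambda(b)-C$.*

The argument is the comparison of the Mabuchi and Ding functionals, whose arithmetic form appears in [AB]. Lemma 2.2.3 makes it uniform over all models.

*Proof.* Extending the field and normalizing does not increase $\mathcal M$, since the canonical divisor drops by the conductor. So we may assume that the model is defined over a field $k'\supset k(b)$, with generic fiber $X_b\otimes k'$.

Next replace $\mathcal X$ by the normalized graph of $\mathcal X\dashrightarrow\mathcal X_b$. By the projection formula $\mathcal M$ is unchanged. Both $\mathcal L$ and $\mathcal L_0$ are now relatively nef on $\mathcal X$. Let $\overline{\mathcal L}_1$ be $\mathcal L_0$ with the metrics $\|\cdot\|_0^2e^{-\varphi}$ at infinity. Lemma 4.2.1 and (4.2) give
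$$\overline{\mathcal L}_1^{\,n+1}\ge[k':\mathbb Q]\,(h_\lambda(b)-C).$$

We estimate (4.3) with $\overline{\mathcal L}'=\overline{\mathcal L}_1$. By Jensen's inequality, each integral is at least $-\log\int e^\varphi d\nu_0\ge-C$.

Let $E\subset\mathcal X_{\mathfrak p}$ have multiplicity $b_E$, and let $w$ extend the absolute value that it defines. By Proposition 2.3.2(1) and Lemma 4.1.2(1), there is a logarithmic form $\ell$ over $k'$ with $\|\ell\|_0(w)\ge c^{-1}$. By Lemma 2.2.3, it has order at least $0$ along $E$ as a section of $K_{\mathcal X}$. Therefore
$$\operatorname{ord}_E(K_{\mathcal X}-\mathcal L_0)\log N\mathfrak p\ge-b_E\,[k'_{\mathfrak p}:\mathbb Q_p]\log c_p.$$
Since $\sum_Eb_E(\mathcal L^n\cdot E)=V$, we conclude that
$$\overline{\mathcal L}^{\,n}\cdot\overline K_{\mathcal X}\ge\overline{\mathcal L}^{\,n}\cdot\overline{\mathcal L}_1-C[k':\mathbb Q].$$

It remains to use the identity
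$$(n+1)\overline{\mathcal L}^{\,n}\overline{\mathcal L}_1-n\overline{\mathcal L}^{\,n+1}-\overline{\mathcal L}_1^{\,n+1}=-(\overline{\mathcal L}-\overline{\mathcal L}_1)^2\sum_{j=0}^{n-1}(j+1)\,\overline{\mathcal L}^{\,j}\,\overline{\mathcal L}_1^{\,n-1-j}.$$
The class $\overline{\mathcal L}-\overline{\mathcal L}_1$ is vertical. By the local Hodge index theorem [YZ, Theorem 2.1], the square of a vertical class has nonpositive intersection with relatively semipositive classes. So the right side is nonnegative, and the proposition follows. ∎

### 4.3. The upper bound

**Proposition 4.3.1.** *For $b\in U(\overline{\mathbb Q})$ we have $\mathcal M(\mathcal X_b,\overline{\mathcal L}_0)\le h_\lambda(b)+C$.*

*Proof.* By (4.2), it suffices to bound (4.3) above by $C[k':\mathbb Q]$ when $\overline{\mathcal L}=\overline{\mathcal L}'=\overline{\mathcal L}_0$. The integrals are bounded above because $J\le C$. We bound the vertical terms by the discriminant of a general projection.

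Let $e=r^nV$ be the degree of $X_b$. For linear forms $u_0,\dots,u_{n+1}$ on $\mathbb P^N$, put
$$\Phi_b(u,x,T)=R_b(u_1-x_1u_0,\ \dots,\ u_n-x_nu_0,\ u_{n+1}-Tu_0).$$
As a polynomial in $T$, it has degree $e$ and leading coefficient $\pm R_b(u_0,\dots,u_n)$. Its roots are the values of $u_{n+1}/u_0$ on the fiber over $x$ of the projection $\pi=(u_0:\dots:u_n)$.

Let $\Delta_b(u,x)$ be its discriminant. The coefficients of $\Delta_b$ are fixed forms of degree $2e-2$ in those of $R_b$. They have no common zero on the projective variety $B$, because every fiber of $f$ is reduced. For the Gauss norms at finite places, §2.1 then gives
$$|\Delta_b|_v\ge c^{-1}|R_b|_v^{2e-2}.\tag{4.5}$$

Fix $\mathfrak p$. An unramified extension of $k'_{\mathfrak p}$ preserves normality and does not change the normalized local term. After such an extension, we can choose integral forms $u_i$ with
$$|R_b(u_0,\dots,u_n)|_v=|R_b|_v,\qquad|\Delta_b(u,\cdot)|_v=|\Delta_b|_v.$$
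The first equality says that $\pi$ is a finite morphism from $\mathcal X_b$ to $\mathbb P^n$ over the valuation ring. The function $u_{n+1}/u_0$ is integral over the local ring at the generic point of the special fiber of $\mathbb P^n$. By (4.5), its discriminant has absolute value at least $c^{-1}$.

The discriminant of the integral closure divides this one, and is the norm of the different. So the exponents $d_E$ of the different satisfy
$$\sum_Ed_E\,(\mathcal O(1)^n\cdot E)\log N\mathfrak p\le[k'_{\mathfrak p}:\mathbb Q_p]\log c_p.$$

Let $\eta=\pi^*(dx_1\wedge\dots\wedge dx_n)$. As a section of $K_{\mathcal X_b}$, it has order $d_E$ along $E$. Since $u_0$ does not vanish along $E$, the form $\eta$ is an integral combination there of the forms $dz_I$ of Lemma 4.1.2(2). Hence $\|\eta\|_0\le c$ at $E$, and
$$\operatorname{ord}_E(K_{\mathcal X_b}-\mathcal L_0)\log N\mathfrak p\le d_E\log N\mathfrak p+b_E[k'_{\mathfrak p}:\mathbb Q_p]\log c_p.$$
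The term of $\mathfrak p$ in (4.3) is therefore at most $(r^{-n}+V)[k'_{\mathfrak p}:\mathbb Q_p]\log c_p$. As $c_p=1$ for almost all $p$, the sum over $\mathfrak p$ is at most $C[k':\mathbb Q]$. ∎

Propositions 4.2.2 and 4.3.1 give (4.1). This completes the proof of Theorem 1.1.
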